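\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\sd}{\mathsf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\sB}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\begin{document}
\title{Analyticity of Gaussian free field percolation observables\\ on transitive graphs}
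\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that cluster observables of Gaussian free field level-sets are analytic at every level $h\neq h_*$ on all transient transitive graphs of polynomial growth and on all unimodular nonamenable transitive graphs. Panagiotis and Severo proved this for $\Z^d$. The main step is an exponential tail for the capacity of a finite cluster, and to obtain it we prove that the phase transition is sharp on these graphs. On an arbitrary transient transitive graph, we show that $h_*$ is finite, that the subcritical phase is sharp, and that observables of polynomial growth are smooth on $(h_*,\infty)$.
\end{abstract}

\section{Introduction}

\textbf{Motivation and main results.}
Let $G=(V,E)$ be a connected, locally finite, vertex-transitive and transient graph, with origin $o$. The Gaussian free field (GFF) $\varphi$ on $G$ is the centered Gaussian field whose covariance is the Green function $g$ of simple random walk. For $h\in\R$ and a finite set $X\subset V$, let $\cC_X(h)$ be the set of vertices connected to $X$ in $\{\varphi\geq h\}$. The percolation density and the critical level are
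\[
\theta(h):=\Pr[|\cC_o(h)|=\infty],\qquad h_*:=\sup\{h:\theta(h)>0\}.
\]
One always has $h_*\geq0$, by Bricmont, Lebowitz \& Maes \cite{BLM}. This paper asks whether $h_*$ is the only singularity of $\theta$ and of similar functions.

For $G=\Z^d$, $d\geq3$, Panagiotis \& Severo \cite{PS} showed that it is. Their proof starts from the sharpness theorem of Duminil-Copin, Goswami, Rodriguez \& Severo \cite{DGRS}, whose subcritical half was later extended to many Gaussian fields on $\Z^d$ and $\R^d$ by Muirhead \cite{Mui}. On other graphs, \cite{PS} gives analyticity only on $(-\infty,0)$, and it lists sharpness and the finiteness of $h_*$ as open problems. Finiteness is known under regular volume growth and Green function decay \cite{DPR}. Regular trees have been analysed through their branching structure \cite{AC,CL}, which gives in particular the continuity of $\theta$. We know of no graph other than $\Z^d$ for which analyticity on $\R\setminus\{h_*\}$ has been proved.

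Much more is known for Bernoulli percolation. Supercritical analyticity is due to Georgakopoulos \& Panagiotis \cite{GP} on $\Z^d$, to Hermon \& Hutchcroft \cite{HH} on nonamenable transitive graphs, and to Martineau \& Panagiotis \cite{MP} on transitive graphs of polynomial growth. In the last class, supercritical sharpness had been obtained by Contreras, Martineau \& Tassion \cite{CMT}. Diskin, Easo, Radhakrishnan, Sudakov \& Tassion \cite{DERST} recently proved supercritical sharpness on all transitive graphs.

Following \cite{PS}, an \emph{observable} is a complex function $F$ of the finite subsets of $V$, and
\[
\overline F^X(h):=\Ex\big[F(\cC_X(h))\one_{|\cC_X(h)|<\infty}\big].
\]
Write $\overline S$ for the union of $S$ and its neighbours, and $\cp$ for the capacity. Then $F$ has \emph{subexponential growth} if $|F(S)|\leq e^{o(\cp(\overline S))}$ as $\cp(\overline S)\to\infty$, and \emph{polynomial growth} if $|F(S)|\leq C(1+\cp(\overline S))^C$.

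\begin{theorem}\label{thm:main}
Let $G$ be a transient transitive graph which either has polynomial growth, or is nonamenable and unimodular. If $F$ has subexponential growth and $X$ is finite, then $\overline F^X$ is well-defined and analytic on $\R\setminus\{h_*\}$.
\end{theorem}

The theorem covers every Cayley graph of $\Z^d$ with $d\geq3$, of the Heisenberg group, of a non-elementary hyperbolic group, or of any other nonamenable group. The hypercubic case is \cite[Theorem 1.1]{PS}. Taking $F\equiv1$ and $F(S)=|S|$ gives the following.

\begin{corollary}
On these graphs, $\theta$ and the truncated susceptibility $\Ex[|\cC_o(h)|\one_{|\cC_o(h)|<\infty}]$ are analytic on $\R\setminus\{h_*\}$.
\end{corollary}

As in \cite{PS}, analyticity follows from a tail bound for the events
\[
A_N^X(h):=\{|\cC_X(h)|<\infty,\ N-1\leq\cp(\overline{\cC_X(h)})<N\}.
\]

\begin{theorem}\label{thm:exp}
Let $G$ be as in Theorem~\ref{thm:main}. For every $\varepsilon>0$ and finite $X$, there are $c,C\in(0,\infty)$ such that $\Pr[A_N^X(h)]\leq Ce^{-cN}$ whenever $N\geq1$ and $|h-h_*|\geq\varepsilon$.
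\end{theorem}

The lower bounds on capacity recalled in Section~\ref{sec:pot} turn this into a bound on the volume.

\begin{corollary}
Let $G$ be as in Theorem~\ref{thm:main} and $h\neq h_*$. Then $\Pr[n\leq|\cC_o(h)|<\infty]$ is at most $C\exp\{-cn^{(d-2)/d}\}$ if $G$ has growth of degree $d$, and at most $Ce^{-cn}$ if $G$ is nonamenable.
\end{corollary}

In the subcritical phase, part of the argument needs no assumption on the geometry.

\begin{theorem}\label{thm:general}
Let $G$ be any transient transitive graph. Then $h_*<\infty$, and for every $h>h_*$ there is $c>0$ such that $\Pr[|\cC_o(h)|\geq n]\leq\exp\{-cn^{1/5}\}$ for all $n\geq1$. For $F$ of polynomial growth, $\overline F^X$ is $C^\infty$ on $(h_*,\infty)$. If $G$ is nonamenable, the conclusions of Theorems~\ref{thm:main} and~\ref{thm:exp} hold on $(h_*,\infty)$ without unimodularity.
\end{theorem}

We do not prove analyticity for amenable graphs of superpolynomial growth, nor in the supercritical phase of nonunimodular graphs.

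\medskip
\textbf{About the proof.}
The passage from Theorem~\ref{thm:exp} to Theorem~\ref{thm:main} is taken from \cite{PS}. Most of the work lies in the a priori estimates which, on $\Z^d$, were supplied by \cite{DGRS}. We do not use the results of \cite{DGRS}, even for $\Z^d$.

In the subcritical phase we prove a Gaussian form of the OSSS inequality \cite{OSSS,DRT} and apply it with a ghost field, as Hutchcroft did in \cite{Hut}. The idea of treating small scales by OSSS and large scales by a direct bound is Muirhead's \cite{Mui}. Our small-scale field is a massive GFF, so that no tiling of the graph is needed. With mass $\lambda$, the inequality gives exponential decay at a rate of order $\lambda$. On a nonamenable graph, removing the mass costs only $O(\lambda^{3/2})$ in this rate.

In the supercritical phase we show that a large finite cluster would have to pass near many vertices of infinite clusters at a higher level. This is unlikely, by a repulsion estimate in the spirit of Pete \cite{Pete}. On nonamenable graphs these vertices come from a theorem of Benjamini, Lyons \& Schramm \cite{BLS}, also used in \cite{HH}, together with Gaussian concentration.

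For polynomial growth we need local uniqueness, and we follow the plan of \cite{DGRS}. If disconnection is not too unlikely, the GFF can be compared with a finite-range field. For that field, an adaptation of the argument of \cite{DERST} shows that disconnection is very unlikely. Large clusters are then merged by sprinkling, as in Benjamini \& Tassion \cite{BT}. The main new tool is Lemma~\ref{lem:glue}. It bounds the probability that a whole region is pivotal in terms of \emph{unconditional} connection and disconnection probabilities, and it replaces the bridging constructions of \cite{DGRS}. Finally, we show that a connected set of large capacity contains a large sparse set from a small family. The building blocks are Cantor-like sets, related to those of \cite{GRS}. Unlike in \cite{PS}, bad events at a single scale then suffice.

\medskip
\textbf{Organization of the paper.}
Section~\ref{sec:pot} contains preliminaries and the analytic extension. In Section~\ref{sec:exp} we deduce the three theorems from Propositions~\ref{prop:sub}, \ref{prop:coarse} and~\ref{prop:unique}. The coarse graining (Proposition~\ref{prop:coarse}) is carried out in Section~\ref{sec:coarse}. The subcritical and supercritical estimates (Propositions~\ref{prop:sub} and~\ref{prop:unique}) are proved in Sections~\ref{sec:sub} and~\ref{sec:sup}.

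\section{Potential theory and analytic extension}\label{sec:pot}

Let $D$ be the degree of $G$ and $|x-y|$ the graph distance. We write $S^{+r}$ for the set of vertices within distance $r$ of $S$, $B_r(x):=\{x\}^{+r}$, $B_r:=B_r(o)$ and $\partial B_r(x):=\{y:|x-y|=r\}$. Constants $c,C$ may change from line to line and may depend on $G$ and on the levels that have been fixed.

Let $p_n$ be the transition kernel of simple random walk and $\Delta f(x):=\sum_{y\sim x}(f(y)-f(x))$, so that $g=D^{-1}\sum_np_n=(-\Delta)^{-1}$. We use the following classical facts, for which see \cite{Woess,HS}. On every transient transitive graph,
\begin{equation}\label{eq:heat}
p_n(x,y)\leq C(n+1)^{-3/2}.
\end{equation}
If $G$ is nonamenable, the spectrum of $-\Delta$ on $\ell^2(V)$ is bounded away from $0$. If $G$ has polynomial growth, then it is unimodular and, for some integer $d\geq3$ and all $r,n\geq1$,
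\begin{equation}\label{eq:poly}
|B_r|\asymp r^d,\qquad p_n(x,y)\leq Cn^{-d/2}e^{-c|x-y|^2/n},\qquad g(x,y)\asymp(1+|x-y|)^{2-d}.
\end{equation}

The equilibrium measure $e_K$ of a finite set $K$ is the measure on $K$ for which $\sum_yg(x,y)e_K(y)$ is the probability that the walk from $x$ visits $K$. Its mass $\cp(K)$ is increasing and subadditive in $K$, and is at most $D|K|$. By the symmetry of $g$, if the walk from each point of $K$ visits $K'$ with probability at least $a$, then $\cp(K')\geq a\,\cp(K)$. In particular $\cp(\overline K)\leq D\,\cp(K)$, and a set separating $K$ from infinity has capacity at least $\cp(K)$. The variational bound $\cp(K)\geq|K|^2/\sum_{x,y\in K}g(x,y)$ gives $\cp(K)\geq c|K|^{1/3}$ in general, $\cp(K)\geq c|K|^{(d-2)/d}$ under \eqref{eq:poly}, and $\cp(K)\geq c|K|$ if $G$ is nonamenable.

\begin{proposition}[{\cite[Section 2]{PS}}]\label{prop:analytic}
If $\Pr[A_N^X(h)]$ decays exponentially in $N$, uniformly for $h$ in an open interval, then $\overline F^X$ is analytic there for every $F$ of subexponential growth. If the decay is uniformly superpolynomial, then $\overline F^X$ is $C^\infty$ there for every $F$ of polynomial growth.
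\end{proposition}

\begin{proof}
We recall the argument. For finite $S$, put $K=\overline S\cup X$ and $M=\sum_xe_K(x)\varphi_x$. The variable $M$ has variance $\cp(K)$, and has covariance $1$ with $\varphi_y$ for each $y\in K$. For real $h$ and $z$, the Cameron--Martin formula therefore gives
\[
\Pr[\cC_X(h+z)=S]=\Ex\big[e^{-zM-z^2\cp(K)/2}\one_{\cC_X(h)=S}\big].
\]
The right side is entire in $z$. Only finitely many $S$ contribute to $\overline F_N^X(h):=\Ex[F(\cC_X(h))\one_{A_N^X(h)}]$. This function thus has an entire extension, and taking $z=it$ above shows that
\[
|\overline F_N^X(h+it)|\leq e^{t^2(N+\cp(X))/2}\,\Ex\big[|F(\cC_X(h))|\one_{A_N^X(h)}\big].
\]
In the first case, $\sum_N\overline F^X_N$ converges uniformly for small $|t|$. In the second, Cauchy's estimate on discs of radius $N^{-1/2}$ shows that each series of derivatives converges locally uniformly.
\end{proof}

Let $q:=(-\Delta)^{-1/2}=D^{-1/2}\sum_n4^{-n}\binom{2n}{n}p_n$, a nonnegative invariant kernel. We realize the field as
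\[
\varphi_x=\sum_zq(x,z)Z_z,\qquad (Z_z)_{z\in V}\text{ i.i.d.\ standard Gaussian}.
\]
Thus $\varphi$ is ergodic and increasing in $Z$, and Harris' inequality applies. Under \eqref{eq:poly} we have $q(x,z)\leq C(1+|x-z|)^{1-d}$, and we set
\[
\varphi^L_x:=\sum_{z\in B_L(x)}q(x,z)Z_z,\qquad\xi^L:=\varphi-\varphi^L,\qquad a_L:=\sum_{z\in B_L}q(o,z)\leq CL.
\]
We also write $\varphi^\infty=\varphi$. Since $\sum_{z\notin B_L}q(o,z)^2\leq CL^{2-d}$ and $q\geq0$, for $L\leq L'\leq\infty$ and $u>0$,
\begin{equation}\label{eq:tail}
0\leq\Ex[\xi^L_x\xi^L_y]\leq C\max(L,|x-y|)^{2-d},\qquad\Pr[|\varphi^{L'}_x-\varphi^L_x|>u]\leq2e^{-cu^2L}.
\end{equation}

The last preliminary is the rotation argument of Maurey and Pisier \cite{Pisier}, applied to an increasing set.

\begin{lemma}\label{lem:rot}
Let $W,W',W''$ be independent centered Gaussian vectors in $\R^k$, where $W'$ and $W''$ have the same law and $\Gamma=W+W'$ is nondegenerate. Let $A\subset\R^k$ be an increasing Borel set and $I_y:=\partial_{a_y}\Pr[\Gamma+a\in A]|_{a=0}$. Then
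\[
\Ex|\one_A(W+W')-\one_A(W+W'')|\leq2\sum_y\mathrm{Var}(W'_y)^{1/2}I_y.
\]
\end{lemma}

\begin{proof}
Put $W_u=W'\cos u+W''\sin u$. Both $W_u$ and its derivative $\dot W_u$ have the law of $W'$, and $W,W_u,\dot W_u$ are independent. For smooth increasing $f$, it follows that
\[
\Ex\big|\tfrac{d}{du}f(W+W_u)\big|\leq\sum_y\Ex[\partial_yf(\Gamma)]\,\Ex|W_y'|.
\]
Integrate over $[0,\pi/2]$ and let $f$ run through mollifications of $\one_A$. Gaussian integration by parts shows that $\Ex[\partial_yf(\Gamma)]\to I_y$.
\end{proof}

\section{Exponential decay of capacity}\label{sec:exp}

By transitivity and the properties of capacity above, Theorem~\ref{thm:exp} reduces to
\begin{equation}\label{eq:goal}
\Pr[|\cC_o(h)|<\infty,\ \cp(\cC_o(h))\geq N]\leq Ce^{-cN},
\end{equation}
uniformly for $|h-h_*|\geq\varepsilon$. For $h>h_*$, uniformity follows from monotonicity. Theorem~\ref{thm:main} then follows from Proposition~\ref{prop:analytic}.

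\subsection{Two estimates on general transitive graphs}

For $\lambda\in[0,1]$, let $\psi^\lambda$ be the centered Gaussian field with covariance $g_\lambda:=(\lambda-\Delta)^{-1}$. Let $(Y_x)$ be i.i.d.\ standard Gaussian variables, independent of everything else, and set
\[
\omega_h^\lambda:=\{\psi^\lambda\geq h\}\cup\{Y\geq h+\lambda^{-1/4}\}.
\]
The second set is empty for $\lambda=0$, so that $\omega^0_h$ has the law of $\{\varphi\geq h\}$.

\begin{proposition}[Decay of connectivity]\label{prop:sub}
On every transient transitive graph, $h_*<\infty$. For every $h>h_*$, there are $c,\lambda_0,n_0>0$ such that for all $\lambda\in[0,\lambda_0]$ and $n\geq n_0$,
\[
\Pr[\text{the cluster of $o$ in $\omega^\lambda_h$ has size at least $n$}]\leq\exp\{-c\max(n^{1/5},\lambda n)\}.
\]
\end{proposition}

The case $\lambda=0$ and Proposition~\ref{prop:analytic} give Theorem~\ref{thm:general}, except for its last sentence, which is proved in Section~\ref{sec:nonam}.

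For the supercritical phase, fix $h_0<h'$, an integer $R\geq1$ and $M\geq|h_0|+|h'|$. Call a vertex $x$ \emph{tame} if it lies in an infinite cluster of $\{\varphi\geq h'\}$ and $|\varphi|\leq M$ on $B_{R+1}(x)$.

\begin{lemma}[Repulsion]\label{lem:repel}
There is $c=c(h_0,h',R,M)>0$ such that for all $h\leq h_0$ and $t>0$,
\[
\Pr[\cC_o(h)\text{ is finite and }\cC_o(h)^{+R}\text{ contains at least $t$ tame vertices}]\leq e^{-ct}.
\]
\end{lemma}

\begin{proof}
Condition on the sets $\{\varphi\geq h'\}$ and $\{|\varphi|\leq M\}$, which determine the tame vertices. Let $y$ be within distance $R$ of a tame vertex. Given also the field off $y$, the value $\varphi_y$ is Gaussian with variance $1/D$ and mean in $[-M,M]$, conditioned to lie in $[-M,h')$ or in $[h',M]$. Hence $y$ is open, meaning $\varphi_y\geq h$, with conditional probability at least some $c_0>0$.

Explore $\cC_o(h)$ by revealing whether $o$ is open and then, one at a time, whether neighbours of revealed open vertices are open. A tame vertex $x$ is \emph{fresh} until an open vertex of $B_{R+1}(x)$ is revealed. Suppose that revealing $y$ ends the freshness of some $x$ while no trial is in progress. We then start a \emph{trial}: we reveal the successive vertices of a geodesic from $y$ to $x$, and stop at the first closed one. The vertices after $y$ lie in $B_R(x)$, and none has been revealed before, because $x$ was fresh. The trial therefore reaches $x$ with conditional probability at least $c_0^{R+1}$, in which case $\cC_o(h)$ is infinite.

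Freshness is lost only at the start of a trial or during one, and one trial affects at most $(R+2)|B_{R+1}|$ tame vertices. On the event in the statement, there are thus at least $t/((R+2)|B_{R+1}|)$ trials, and all of them fail.
\end{proof}

\subsection{Nonamenable graphs}\label{sec:nonam}

Here we prove exponential decay of the volume, which implies \eqref{eq:goal}. An \emph{$n$-animal} is a connected set of $n$ vertices containing $o$. There are at most $(eD)^n$ of them. A centered Gaussian vector $W\in\R^k$ whose covariance has operator norm at most $\sigma^2$ satisfies $\Ex[e^{\|W\|^2/4\sigma^2}]\leq2^{k/2}$, and hence
\begin{equation}\label{eq:chi}
\Pr[\|W\|^2\geq u\sigma^2k]\leq2^{k/2}e^{-uk/4}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:goal} for nonamenable $G$ and $h>h_*$]
Let $\eta=(h-h_*)/2$ and realize $\psi^\lambda$ as $(\lambda-\Delta)^{-1/2}Z$. By the spectral gap, $\|q-(\lambda-\Delta)^{-1/2}\|\leq C\lambda$. By \eqref{eq:chi} and a union bound, with probability at least $1-e^{-n}$ every $n$-animal has at most $C\lambda^2n$ vertices at which $|\varphi-\psi^\lambda|>\eta$.

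Suppose that this holds and that $\cC_o(h)$ contains an $n$-animal. Given $Z$, each exceptional vertex of this animal lies in $\{Y\geq h-\eta+\lambda^{-1/4}\}$ independently with probability at least $\exp\{-C\lambda^{-1/2}\}$. If all of them do, the animal lies in $\omega^\lambda_{h-\eta}$. Proposition~\ref{prop:sub} now gives, for $\lambda\in(0,\lambda_0]$ and $n\geq n_0$,
\[
\Pr[|\cC_o(h)|\geq n]\leq e^{-n}+\exp\{C\lambda^{3/2}n-c\lambda n\}.
\]
The constants do not depend on $\lambda$, so it suffices to fix $\lambda$ small.
\end{proof}

For $h<h_*$ we use the following theorem from \cite[Section 3]{BLS}. \emph{Let $\omega$ be an invariant percolation on a unimodular nonamenable transitive graph. Suppose that $\omega$ a.s.\ has a unique infinite cluster, or a.s.\ has a cluster with at least three ends. Then there is a jointly invariant random subgraph $\omega'\subset\omega$ which is a.s.\ nonempty and has positive edge-isoperimetric constant $\iota(\omega')$.}

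The theorem applies to $\{\varphi\geq a\}$ for all $a<h_*$. Indeed, $\varphi$ is ergodic, and raising it by a constant on a finite set gives an equivalent law. By the usual merging argument, the number of infinite clusters is then a.s.\ $1$ or a.s.\ $\infty$, and in the second case some cluster has at least three ends.

\begin{proof}[Proof of \eqref{eq:goal} for unimodular nonamenable $G$ and $h<h_*$]
Let $h\leq h_0<h'<h''<h_*$. For finite $T$, let $\mathsf N_a(T)$ be the largest number of disjoint infinite paths in $\{\varphi\geq a\}$ that start in $T$. By Menger's theorem, some set $\Pi$ of size $\mathsf N_{h''}(T)$ meets all such paths at level $h''$. Take $\omega'\subset\{\varphi\geq h''\}$ as above. The vertices connected to $T$ in $\omega'\setminus\Pi$ form a finite set with at most $D|\Pi|$ boundary edges in $\omega'$. Thus $|T\cap\omega'|\leq(1+D/\iota(\omega'))|\Pi|$. By invariance, $\Ex[\mathsf N_{h''}(T)]\geq4c_1|T|$ for some $c_1>0$ independent of $T$. As $\mathsf N_{h''}(T)\leq|T|$, we get $\Pr[\mathsf N_{h''}(T)\geq2c_1|T|]\geq2c_1$.

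The operator $q$ is bounded. Adding to $Z$ a vector of squared norm at most $c|T|$ therefore changes $\varphi$ by more than $h''-h'$ at no more than $c_1|T|$ vertices. The Gaussian isoperimetric inequality \cite{Borell} yields
\[
\Pr[\mathsf N_{h'}(T)<c_1|T|]\leq Ce^{-c|T|}.
\]
By nonamenability, $|S^{+R}|\geq(1+c)^R|S|$ for all finite $S$. Fix $R$ large and take a union bound. With probability at least $1-Ce^{-n}$, for every $n$-animal $S$ the set $S^{+R}$ contains $2n$ vertices of infinite clusters of $\{\varphi\geq h'\}$. By \eqref{eq:chi}, with probability at least $1-e^{-n}$ the sum of $\varphi^2$ over $S^{+(2R+1)}$ is at most $C_Rn$ for every $n$-animal $S$. On both events, at least $n$ of the $2n$ vertices are tame, provided $M$ is large. Lemma~\ref{lem:repel} gives $\Pr[|\cC_o(h)|=n]\leq Ce^{-n}+e^{-cn}$, uniformly in $h\leq h_0$.
\end{proof}

\subsection{Graphs of polynomial growth}

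Assume now that \eqref{eq:poly} holds. For an integer $\rho\geq1$, let $\cN\ni o$ be a maximal set of vertices at mutual distances at least $\rho$. On $\cN$ we use the metric and the kernel
\[
\sd(x,y):=|x-y|/\rho,\qquad\sg(x,y):=(1+\sd(x,y))^{2-d}.
\]
A subset of $\cN$ is \emph{linked} if it is connected for the relation $\sd\leq3$. An \emph{interface} is a finite linked set $S$ with $\sd(o,S)\leq\diam_{\sd}(S)+5$.

\begin{proposition}[Coarse graining]\label{prop:coarse}
There are a constant $C_0$, independent of $\rho$, and families $\cT_J$, $J\geq0$, of finite subsets of $\cN$ such that:
\begin{enumerate}[(a)]
\item $|\cT_J|\leq\exp\{C_02^J\}$;
\item every $T\in\cT_J$ satisfies $|T|\geq2^J/C_0$ and $\max_{x\in T}\sum_{y\in T}\sg(x,y)\leq C_0$;
\item every interface $S$ with $\cp(S^{+2\rho})\geq C_0\rho^{d-2}2^J$ contains a member of $\bigcup_{J'\geq J}\cT_{J'}$.
\end{enumerate}
\end{proposition}

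Let $K\geq1$ and $\eta>0$. For each $x\in\cN$, let $\mathcal G_x$ be an event that depends only on $Z$ in $B_{K\rho}(x)$. We call $x$ \emph{good} if $\mathcal G_x$ occurs and $|\xi^\rho|\leq\eta$ on $B_{K\rho}(x)$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:peierls}
There are $\delta,\rho_0>0$, depending on $K$ and $\eta$, such that the following holds. Suppose that $\rho\geq\rho_0$ and $\Pr[\mathcal G_x]\geq1-\delta$ for all $x$. Then, for some $c_\rho>0$ and all large $N$,
\[
\Pr[\text{some interface $S$ with $\cp(S^{+2\rho})\geq N$ has at most $c_\rho N$ good points}]\leq e^{-c_\rho N}.
\]
\end{lemma}

\begin{proof}
Fix $T\in\cT_{J'}$. If half of its points are bad, then a quarter of them are bad for the same reason. Any quarter of $T$ contains $c_K|T|$ points at mutual distances larger than $2K\rho$. So $\mathcal G_x$ fails on a quarter of $T$ with probability at most $2^{|T|}\delta^{c_K|T|}$.

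In the other case, there are $T'\subset T$, vertices $y_x\in B_{K\rho}(x)$ and signs such that $\sum_{x\in T'}\pm\xi^\rho_{y_x}\geq\eta|T|/4$. There are at most $(1+2|B_{K\rho}|)^{|T|}$ such sums. Each has variance at most $C_K\rho^{2-d}|T|$, by \eqref{eq:tail} and (b), and so exceeds $\eta|T|/4$ with probability at most $\exp\{-c_K\eta^2\rho^{d-2}|T|\}$.

For small $\delta$ and large $\rho$, half of $T$ is therefore bad with probability at most $\exp\{-2C_02^{J'}\}$. Let $J$ be maximal with $C_0\rho^{d-2}2^J\leq N$, and take $c_\rho$ so small that $c_\rho N\leq2^J/(2C_0)$. We conclude by (c), (a) and a union bound over $J'\geq J$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for polynomial growth and $h>h_*$]
Take $\eta=(h-h_*)/3$ and $K=3$. Let $\mathcal G_x$ be the event that no path in $\{\varphi^\rho\geq h-\eta\}$ joins $B_\rho(x)$ to $\partial B_{2\rho}(x)$. By \eqref{eq:tail} and Proposition~\ref{prop:sub} at level $h-2\eta$, its probability tends to $1$ as $\rho\to\infty$. Fix $\rho$ such that Lemma~\ref{lem:peierls} applies. If $\cC_o(h)$ is finite with capacity at least $N$, and $N$ is large, then its diameter exceeds $4\rho$. In that case $S=\cN\cap\cC_o(h)^{+\rho}$ is an interface with no good point, and $S^{+2\rho}\supset\cC_o(h)$.
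\end{proof}

In the supercritical phase, the events $\mathcal G_x$ are provided by the following result.

\begin{proposition}[Local uniqueness]\label{prop:unique}
There is $K\geq3$ such that the following holds for every $h<h_*$ and $\delta>0$. For arbitrarily large $L$, and $\rho=\lceil\exp(L^{0.65})\rceil$, there is $u\geq h$ such that, with probability at least $1-\delta$:
\begin{enumerate}[label=(U\arabic*)]
\item some cluster $\cC$ of $\{\varphi^L\geq u\}\cap B_{K\rho}$ satisfies $\cC^{+L}\supset B_{4\rho}$;
\item at most one cluster $\cC$ of $\{\varphi^L\geq u\}\cap B_{2K\rho}$ satisfies $\cC^{+L}\supset B_\rho$.
\end{enumerate}
\end{proposition}

We also need a geometric fact \cite[Lemma 2.1]{CMT}, which rests on \cite{Timar}. \emph{There is $R_0$ such that every minimal set of vertices separating $o$ from infinity is connected for the relation $|x-y|\leq R_0$.}

\begin{proof}[Proof of \eqref{eq:goal} for polynomial growth and $h<h_*$]
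Let $h\leq h_0<h_*$, $\eta=(h_*-h_0)/4$ and $h'=h_0+\eta$. Apply Proposition~\ref{prop:unique} at level $h_0+3\eta$. Let $\mathcal G_x$ be the event that (U1) and (U2) hold for the balls centered at $x$, and that $|\varphi^\rho-\varphi^L|\leq\eta$ and $|\varphi^\rho|\leq\rho$ on $B_{2K\rho}(x)$. By \eqref{eq:tail}, we can fix $L$ such that $\rho\geq\max(L,R_0+2)$ and Lemma~\ref{lem:peierls} applies with $3K$ in place of $K$.

If $x$ and $y$ are good and $\sd(x,y)\leq3$, then the $L$-neighbourhoods of their clusters from (U1) both contain $B_\rho(x)$. By (U2), these clusters are connected in $\{\varphi^L\geq u\}\cap B_{2K\rho}(x)$, which is a subset of $\{\varphi\geq h'\}$. Let $\mathcal I$ be the union of the infinite linked sets of good points. For $x\in\mathcal I$, the ball $B_L(x)$ thus contains a vertex that is tame for $R=2\rho$ and $M=\rho+\eta+|h_0|+|h'|$.

Suppose that $\cC=\cC_o(h)$ is finite with capacity at least $N$, and put $W=\mathcal I\cap\cC^{+\rho}$. A vertex lies in a bounded number of the balls $B_L(x)$, $x\in\cN$. By Lemma~\ref{lem:repel}, we may therefore assume that $|W|\leq c_\rho N$, at the price of an error $e^{-cN}$. Let $\mathcal B$ be the union of $W$ and the set of bad points. By Lemma~\ref{lem:peierls}, it remains to find an interface $S\subset\mathcal B$ with $\cp(S^{+2\rho})\geq N$.

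Let $\gamma$ be an infinite self-avoiding path starting in $\cC$. The set $\cN\cap\gamma^{+\rho}$ is infinite and linked, and it meets $\cC^{+\rho}$. It therefore meets $\mathcal B$, which means that $\gamma$ meets $\mathcal B^{+\rho}$. Let $\Omega$ be the set of endpoints of paths from $\cC$ that avoid $\mathcal B^{+\rho}$, except possibly at their last vertex. Then $\Omega$ is finite and connected, it contains $\cC$, and $\overline\Omega\setminus\Omega\subset\mathcal B^{+(\rho+1)}$.

Choose a minimal set $\Pi\subset\overline\Omega\setminus\Omega$ separating $o$ from infinity. It also separates $\cC$ from infinity, so $\cp(\Pi)\geq N$. It meets both halves of a bi-infinite geodesic through $o$, so $\dist(o,\Pi)\leq\diam(\Pi)/2$. Put $S=\mathcal B\cap\Pi^{+(\rho+1)}$. Then $\Pi\subset S^{+(\rho+1)}$, and $S$ is linked because $2(\rho+1)+R_0\leq3\rho$. Hence $S$ is the required interface.
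\end{proof}

\section{Coarse graining construction}\label{sec:coarse}

This section is deterministic. Distances, diameters and the balls $\sB(x,r)\subset\cN$ refer to $\sd$, and constants do not depend on $\rho$. By \eqref{eq:poly}, an $s$-separated subset of a ball of radius $r\geq s$ has at most $C(r/s)^d$ points. Put $A=100$.

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
\emph{The families.} Let $C_1$ be a large constant. Let $\cT_J$ consist of the sets $T\subset\sB(o,3A^{J+1})$ that satisfy (b) with constant $C_1$ and that, for each $0\leq l\leq J$, can be covered by $C_12^{J-l}$ balls of radius $2A^l$.

To count them, fix maximal $A^l$-separated sets $\cN_l\subset\cN$, with $\cN_0=\cN$. The set $T_l=\{z\in\cN_l:\sd(z,T)\leq A^l\}$ has at most $C2^{J-l}$ points. There are boundedly many choices for $T_J$. Given $T_l$, the set $T_{l-1}$ is a subset of the at most $C2^{J-l}$ points of $\cN_{l-1}$ within distance $2A^l$ of $T_l$. Finally, $T\subset T_0$. Multiplying the numbers of choices proves (a).

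\smallskip
\emph{Cantor sets.} Let $S$ be an interface and $x\in S$. Put $T(x,0)=\{x\}$. If $j\geq1$ and $A^j\leq\diam(S)$, then, as $S$ is linked, there is $x'\in S$ with $A^j/4\leq\sd(x,x')\leq A^j/4+3$. Put
\[
T(x,j)=T(x,j-1)\cup T(x',j-1).
\]
By induction, $T(x,j)\subset\sB(x,A^j/2)$, and its two halves are at distance at least $A^j/5$. So it has $2^j$ points, it is covered by $2^{j-l}$ balls of radius $A^l$ for each $l\leq j$, and for $y\in T(x,j)$,
\begin{equation}\label{eq:cantor}
\sum_{y'\in T(x,j)}\sg(y,y')\leq1+\sum_{i\geq1}2^{i-1}\cdot5A^{-i}\leq2.
\end{equation}
If $A^{J'}\leq\diam(S)<A^{J'+1}$ for some $J'\geq J$, then $T(x,J')\in\cT_{J'}$, and (c) holds.

\smallskip
\emph{Interfaces of small diameter.} Now let $S$ be as in (c), with $\diam(S)<A^J$. Move the equilibrium mass of each $v\in S^{+2\rho}$ to a point $y\in S$ with $|v-y|\leq2\rho$. By \eqref{eq:poly}, $g(x,v)\geq c\rho^{2-d}\sg(x,y)$ for $x\in S$. If $C_0$ is large, rescaling therefore gives a measure $\mu$ on $S$ with
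\begin{equation}\label{eq:mu}
\mu(S)=2^J,\qquad\sum_z\sg(x,z)\mu(z)\leq1\quad\text{for all }x\in S.
\end{equation}
For $x\in S$, let $j(x)$ be the least $j\geq0$ such that $\mu(\sB(x,A^l))\geq2^l$ for all $j\leq l\leq J$. Note that $j(x)\leq J$. Put $r(x)=A^{j(x)-1}$. Then $\mu(\sB(x,r(x)))<2^{j(x)-1}$ if $j(x)\geq1$, and $\mu(\sB(x,r(x)))=\mu(x)\leq1$ otherwise.

Choose $x_1,x_2,\dots\in S$ successively, each maximizing $r$ among the points not covered by the earlier balls $\sB(x_i,r(x_i))$. Write $j_i=j(x_i)$ and $r_i=r(x_i)$, and let $S_i$ be the set of points of $S$ first covered at step $i$. The sets $S_i$ partition $S$, and $\sd(x_i,x_{i'})>\max(r_i,r_{i'})$ for $i\neq i'$. The balls $\sB(x_i,A^j)$ with $j_i=j$ have bounded overlap and mass at least $2^j$. Hence
\begin{equation}\label{eq:count}
|\{i:j_i=j\}|\leq C2^{J-j}.
\end{equation}
Discard the indices with $\mu(S_i)<c$. By \eqref{eq:count}, for small $c$ this removes at most half of the mass.

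For each remaining $i$, let $k_i\geq0$ be maximal with $2^{k_i}\leq\max(1,\mu(S_i)/4)$, so that $2^{k_i}\asymp\mu(S_i)$. If $k_i\geq1$, then $k_i\leq j_i-2$, and $\diam(S)>r_i$ because $\sB(x_i,r_i)$ does not carry all the mass. So $T^i=T(x_i,k_i)$ is defined and lies in $\sB(x_i,r_i/3)$. These sets are disjoint, and their union $T\subset S$ has size $|T|\asymp2^J$.

We check that $T\in\cT_J$. Let $y\in T^i$, $y'\in T^{i'}$ and $z\in S_{i'}$, with $i\neq i'$. Then $\sd(y,y')\geq\sd(x_i,x_{i'})/3\geq\sd(x_i,z)/6$. By \eqref{eq:cantor} and \eqref{eq:mu},
\[
\sum_{y'\in T}\sg(y,y')\leq2+C\sum_z\sg(x_i,z)\mu(z)\leq C.
\]
Next fix $l\leq J$. By \eqref{eq:count}, the sets $T^i$ with $j_i>l$ are covered by $\sum_{j_i>l}(1+2^{k_i-l})\leq C2^{J-l}$ balls of radius $A^l$. If $j_i\leq l$, then $\mu(\sB(x_i,A^l))\geq2^l$. A maximal $A^l$-separated set of such centers thus has at most $C2^{J-l}$ points, and the balls of radius $2A^l$ around them cover the corresponding sets $T^i$. This proves (c).
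\end{proof}

\section{Decay of connectivity}\label{sec:sub}

In this section, $G$ is any transient transitive graph, and constants do not depend on $\lambda$. Let $\cC$ be the cluster of $o$ in $\omega^\lambda_h$, and set
\[
\theta_n(h):=\Pr[|\cC|\geq n],\qquad\delta_n(h):=\frac{1+\Ex[\min(|\cC|,n)]}{n}.
\]
Both are non-increasing in $h$.

\begin{lemma}\label{lem:osss}
There is $c=c(G)>0$ such that $-\theta_n'\geq c\max(\delta_n^{-1/5},\lambda/\delta_n)\,\theta_n$ whenever $\delta_n\leq1/2$.
\end{lemma}

\begin{proof}
Put $\mu=\max(\lambda,\delta_n^{4/5})\leq1$. Since $g_\lambda-g_\mu$ is positive semidefinite, we can write $\psi^\lambda=\psi^\mu+\xi$ with independent Gaussian summands. If $\mu=\lambda$, then $\xi=0$. In any case, by \eqref{eq:heat},
\[
\mathrm{Var}(\xi_x)\leq C\sum_{k\geq1}k^{-3/2}\min(1,\mu k)\leq C\mu^{1/2}.
\]
We work inside $B_n$. The event $A=\{|\cC|\geq n\}$ is increasing in the vector $\Gamma=(\psi^\lambda,Y)|_{B_n}$. With $I_y$ as in Lemma~\ref{lem:rot}, we have $\sum_yI_y=-\theta_n'$.

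Declare each vertex a \emph{ghost} independently with probability $1/n$. Let $\mathcal H$ be the event that the cluster of $o$ inside $B_n$ contains a ghost. Then $\Pr[\mathcal H]\leq\delta_n$ and $\Pr[\mathcal H\mid A]\geq1-1/e$, so that $\mathrm{Cov}(\one_A,\one_{\mathcal H})\geq\theta_n/10$.

Let $\cF_0$ be generated by $\xi$ and the ghosts. Reveal the coordinates of $(\psi^\mu,Y)$ one at a time: first the two coordinates at each ghost, then those at neighbours of vertices found to be open, for as long as possible. This takes a number $\tau$ of steps and determines $\mathcal H$. A vertex is visited only if it is a ghost or the cluster of one of its neighbours contains a ghost. This has probability at most $D\delta_n$. After time $\tau$, reveal the remaining coordinates in a fixed order. Let $(\cF_t)$ be the resulting filtration.

By Gaussian conditioning,
\[
\Gamma=(\xi,0)+\sum_tN_tv_t,
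\]
where $N_t$ is standard Gaussian and independent of $\cF_{t-1}$, and the vector $v_t$ is $\cF_{t-1}$-measurable. If step $t$ reveals $Y_x$, then $v_t$ is the corresponding unit vector. If it reveals $\psi^\mu_x$, then $v_t=(g^U_\mu(x,\cdot)/g^U_\mu(x,x)^{1/2},0)$. Here $g_\mu^U$ is the massive Green function killed on the set $U$ where $\psi^\mu$ is already known. We have $0\leq g^U_\mu\leq g_\mu$, $g^U_\mu(x,x)\geq1/(D+1)$ and $\sum_xg_\mu(x,y)=1/\mu$. Therefore, for every coordinate $y$,
\begin{equation}\label{eq:reveal}
\Ex\Big[\sum_{t\leq\tau}v_t(y)\Big]\leq C\delta_n/\mu.
\end{equation}

Take independent copies $\tilde\xi$ and $(\tilde N_t)$, and define
\[
\Gamma^t=(\tilde\xi,0)+\sum_{s\leq t}\tilde N_sv_s+\sum_{s>t}N_sv_s.
\]
Given $\cF_t$, the last sum is centered Gaussian. Its covariance is that of $(\psi^\mu,Y)$ minus $\sum_{s\leq t}v_sv_s^{\mathsf T}$, which is $\cF_{t-1}$-measurable. This has two consequences. First, $\Gamma^t$ has the law of $\Gamma$ given $\cF_t$, so $\Gamma^\tau$ has the law of $\Gamma$ and is independent of $\mathcal H$. Second, given $\cF_{t-1}$, the pair $(\Gamma^{t-1},\Gamma^t)$ has the form required in Lemma~\ref{lem:rot}, with $W'=N_tv_t$ and with the unconditional numbers $I_y$. The lemma also applies to $(\Gamma,\Gamma^0)$, with $W'=(\xi,0)$. Since $\{t\leq\tau\}\in\cF_{t-1}$, telescoping and \eqref{eq:reveal} give
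\[
\mathrm{Cov}(\one_A,\one_{\mathcal H})\leq\Ex|\one_A(\Gamma)-\one_A(\Gamma^\tau)|\leq C\big(\mu^{1/4}\one_{\mu>\lambda}+\delta_n/\mu\big)\sum_yI_y.
\]
By the choice of $\mu$, the bracket is at most $2\min(\delta_n^{1/5},\delta_n/\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
Fix $\eta>0$ and put $\varepsilon_k=\exp\{-c2^{k/5}/k^2\}$, with $c$ from Lemma~\ref{lem:osss}. Choose $k_0\geq1$ such that $\sum_{k\geq k_0}k^{-2}\leq\eta$ and $\varepsilon_k\leq2^{-k-2}$ for all $k\geq k_0$. Suppose that, for some $m$ and $a$,
\begin{equation}\label{eq:seed}
\delta_m(a)<2^{-k_0}.
\end{equation}
Starting from $(n_{k_0},h_{k_0})=(m,a)$, define $n_{k+1}=2^{k+3}n_k$ and $h_{k+1}=h_k+k^{-2}$. If $\delta_{n_k}(h_k)\leq2^{-k}$, then integrating Lemma~\ref{lem:osss} gives $\theta_{n_k}(h_{k+1})\leq\varepsilon_k$. In turn,
\[
\delta_{n_{k+1}}(h_{k+1})\leq\frac{1+n_k}{n_{k+1}}+\varepsilon_k\leq2^{-k-1}.
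\]
By induction, at level $a+\eta$ we have $\Ex|\cC|\leq m+\sum_kn_{k+1}\varepsilon_k<\infty$, and this bound does not depend on $\lambda$. Hence $\delta_n(a+\eta)\leq C/n$. One more integration gives $\theta_n(a+2\eta)\leq\exp\{-c\max(n^{1/5},\lambda n)\}$ for $n\geq2C$.

For $\lambda=0$ and $m=2^{k_0+1}$, condition \eqref{eq:seed} holds when $a$ is large. So $h_*<\infty$. Given $h>h_*$, take $\eta=(h-h_*)/3$ and $a=h_*+\eta$. As $\theta(a)=0$, condition \eqref{eq:seed} holds for $\lambda=0$ and some $m$. It involves only the configuration in $B_m$, whose law is continuous at $\lambda=0$. It therefore holds for all small $\lambda$.
\end{proof}

\section{Local uniqueness}\label{sec:sup}

In this section we assume \eqref{eq:poly} and prove Proposition~\ref{prop:unique}. We use the scales
\[
R(L):=\lceil\exp(L^{0.6})\rceil,\qquad R_+(L):=\lceil\exp(L^{0.7})\rceil.
\]
We begin with a weak form of the standard relative isoperimetric inequality. Let $e(U,\Lambda)$ be the number of edges inside $\Lambda$ with exactly one endpoint in $U$.

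\begin{lemma}\label{lem:iso}
For all $U\subset V$ and $r\geq1$, we have $\min(|U\cap B_r|,|B_r\setminus U|)\leq Ce(U,B_{4r})^2$. In particular, a set separating a finite set $S$ from infinity has at least $c|S|^{1/2}$ vertices.
\end{lemma}

\begin{proof}
Join each pair of vertices at distance at most $2s$ by a uniform geodesic. By the mass transport principle, at most $(2s+1)|B_{2s}|$ of these geodesics pass through a given vertex on average. Counting the pairs in $B_s(x)$ separated by $U$, we get
\begin{equation}\label{eq:poincare}
\min(|U\cap B_s(x)|,|B_s(x)\setminus U|)\leq Cs\,e(U,B_{3s}(x)).
\end{equation}
We may assume that $t=e(U,B_{4r})\geq1$. Let $s=C't$, with $C'$ a large integer. If $s\geq r$, apply \eqref{eq:poincare} to $B_r$. Otherwise, for each $x\in B_r$, one of $U$ and $V\setminus U$ occupies a proportion at most $C/C'$ of $B_s(x)$. Balls with adjacent centers share a fixed proportion of their vertices, so this is the same set for all $x\in B_r$. Summing \eqref{eq:poincare} over a maximal $s$-separated subset of $B_r$ gives the bound $Cst$. For the last assertion, let $r\to\infty$.
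\end{proof}

\subsection{Gluing}

An \emph{$L$-model} is a random set $\omega=\{x:\varphi_x^{\ell(x)}\geq h(x)\}$ with deterministic ranges $\ell(x)\in\{L,2L\}$ and deterministic levels $h(x)$. For a bounded increasing function $F$ of finitely many coordinates of $Z$, put
\[
I_z(F):=\Ex[Z_zF]\geq0,\qquad I(F):=\sum_zI_z(F)=\frac{d}{ds}\Ex[F(Z+s)]\Big|_{s=0}.
\]
We identify events with their indicators. Replacing $Z$ by $Z+s$ lowers $h(x)$ by $sa_{\ell(x)}$. In particular, if $F$ is a function of $\{\varphi^L\geq u\}$, then $I(F)=-a_L\frac{d}{du}\Ex[F]$.

\begin{lemma}[Gluing]\label{lem:glue}
Let $A$ be an increasing event that depends on finitely many coordinates, and let $W\subset V$ be finite. Let $E^+,H^+$ be increasing events and $E^-,H^-$ decreasing events, where $H^\pm$ depend only on $Z|_W$. If $E^+\cap H^+\subset A$ and $E^-\cap H^-\subset A^c$, then
\[
\Pr[E^+\cap E^-]\,\Pr[H^+]\,\Pr[H^-]\leq\sum_{z\in W}I_z(A).
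\]
\end{lemma}

\begin{proof}
Let $\Pr_W$ be the conditional law given $Z$ off $W$. It is a product measure, and $\Pr_W[H^\pm]=\Pr[H^\pm]$. Three applications of Harris' inequality give
\[
\Pr_W[E^+\cap E^-]\Pr[H^+]\Pr[H^-]\leq\Pr_W[E^+]\Pr_W[H^+]\cdot\Pr_W[E^-]\Pr_W[H^-]\leq\Pr_W[A]\Pr_W[A^c].
\]
Applying Lemma~\ref{lem:rot} to two independent copies of $Z|_W$ bounds the right side by $\sum_{z\in W}\Ex_W[Z_z\one_A]$. Now take expectations.
\end{proof}

An $L$-model partitions a finite set $\Lambda$ into \emph{classes}: the clusters of $\omega\cap\Lambda$, and the closed vertices as singletons. Let $F$ be an integer-valued function of partitions of $\Lambda$ that does not decrease when classes are merged. Let $F^{ab}$ be its value after merging the classes of $a$ and $b$. If $B_r(a)\subset\Lambda$, then
\begin{equation}\label{eq:merge}
\Ex[F^{ab}-F]\,\Pr[a\lr b\text{ in }B_r(a)]\leq\sum_{z\in B_{r+2L}(a)}I_z(F).
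\end{equation}
To see this, apply Lemma~\ref{lem:glue} with $A=\{F\geq j\}$, $E^+=\{F^{ab}\geq j\}$, $H^+=\{a\lr b\text{ in }B_r(a)\}$, $E^-=A^c$ and $H^-$ the sure event, and sum over $j$.

Our first application counts the clusters that touch the boundary of a ball, an idea that goes back to \cite{AKN}.

\begin{lemma}\label{lem:two}
Let $h<h_*$, let $L$ be large, and put $R=R(L)$. In every $L$-model with levels at most $h$, we have $\Pr[a\lr b\text{ in }B_R(a)]\geq1/R$ whenever $|a-b|\leq11L$.
\end{lemma}

\begin{proof}
Put $\eta=(h_*-h)/4$ and $\ell=\lceil\sqrt L\rceil$, and suppose first that $|a-b|\leq\ell$. Choose $r\in[R/8,R/4]$ with $|\partial B_r|\leq CR^{d-1}$. Let $\Lambda=B_r$, and let $-F$ be the number of classes that meet $\partial B_r$. By the mean value theorem, there is $u\in[h+\eta,h+2\eta]$ such that $I(F)\leq CLR^{d-1}$ in the model $\{\varphi^L\geq u\}$.

For each $a'\in B_{r/2}$, choose an image $(a',b')$ of $(a,b)$ under an automorphism. By Harris' inequality, a geodesic from $a'$ to $b'$ is open with probability at least $c^\ell$. Summing \eqref{eq:merge} over $a'$, with radius $\ell$, we find a pair for which
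\[
\Pr[F^{a'b'}>F]\leq C^\ell L^{d+1}/R=o(1).
\]
On the other hand, by Harris' inequality and \eqref{eq:tail}, both $a'$ and $b'$ are connected to $\partial B_r$ with probability at least $\theta(h+3\eta)^2-o(1)$. They are thus connected to each other in $B_r$ with probability at least $c$. It follows that $a\lr b$ in $\{\varphi^L\geq h+\eta\}\cap B_{R/2}(a)$ with probability at least $c$.

If $|a-b|\leq11L$, intersect at most $11\ell$ such events along a geodesic. By Harris' inequality, $a\lr b$ in $\{\varphi^L\geq h+\eta\}\cap B_R(a)$ with probability at least $c^{11\ell}$. By \eqref{eq:tail}, this set is contained in the given $L$-model, except with probability $e^{-cL}$. Finally, $c^{11\ell}-e^{-cL}\geq1/R$ for large $L$.
\end{proof}

\subsection{Disconnection for finite-range fields}

The next proof adapts the argument of \cite{DERST} for Bernoulli percolation. The midpoints, the seeds and the double counting in Step 2 are theirs. We give the details because the field is dependent.

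\begin{proposition}\label{prop:finite}
Fix $\ell\geq1$ and write $\omega_u=\{\varphi^\ell\geq u\}$. Suppose that $\omega_{h_0}$ has an infinite cluster with positive probability, and let $h<h_0$. Then there is $c>0$ such that $\Pr[B_m\nlr\infty\text{ in }\omega_h]\leq e^{-cm}$ for all large $m$.
\end{proposition}

\begin{proof}
\emph{Step 0: sprinkling.} A \emph{$p$-set} is a random set that contains each vertex independently with probability $p$, independently of everything else. We claim that for $u'<u$ and $k\geq0$, there is $p\in(0,1)$ such that a $p$-set $\zeta$ satisfies the stochastic dominations
\begin{equation}\label{eq:sprinkle}
\omega_u\cup\zeta^{+k}\preceq\omega_{u'},\qquad\omega_u\preceq\omega_{u'}\setminus\zeta.
\end{equation}
Indeed, $\omega_{u'}(Z)=\omega_u(Z+s)$ with $s=(u-u')/a_\ell$. For some $p'>0$, we have $\Pr[Z_z+s<t]\leq(1-p')\Pr[Z_z<t]$ for all $t\leq u/a_\ell$. So $Z+s$ dominates the field obtained by replacing $Z_z$ with $\max(Z_z,u/a_\ell)$ on a $p'$-set. In that field, a vertex is open as soon as its $\ell$-ball lies in the $p'$-set.

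It remains to note that a $p'$-set dominates $\zeta^{+(k+\ell)}$ for small $p$. For this, give each ordered pair $(x,z)$ with $|x-z|\leq k+\ell$ a coin with success probability $p'/|B_{k+\ell}|$. Let $\zeta$ be the set of $x$ whose coins all succeed, and compare it with the set of $z$ for which some coin succeeds. The second domination is proved in the same way, by lowering $Z$.

\smallskip
\emph{Step 1: many contacts.} Fix $h_0>h_1>h_2>h_3>h$ and $k=2\ell+2$. We claim that for each $\varepsilon\in(0,1/4)$ there is $c_\varepsilon>0$ such that, for all finite $S$ and all integers $1\leq t\leq c_\varepsilon|S|^{1/2}$,
\begin{equation}\label{eq:touch}
\Pr[\text{at least $t$ vertices of $S^{+2k}$ lie in infinite clusters of }\omega_{h_3}\setminus S]\geq(1-4\varepsilon)^t.
\end{equation}

We first choose the parameters. Take a $p_1$-set $\zeta_1$ with $\omega_{h_1}\cup\zeta_1^{+k}\preceq\omega_{h_2}$, and $n$ with $(1-p_1)^n\leq\varepsilon$. By Menger's theorem and the second part of \eqref{eq:sprinkle}, the probability that $\omega_{h_1}$ does not contain $n$ disjoint infinite paths from $B_r$ is at most $p^{-n}\Pr[B_r\nlr\infty\text{ in }\omega_{h_0}]$, for some $p>0$ independent of $r$. By ergodicity, we can fix $r$ so that this is at most $\varepsilon^2$. Then take a $p_2$-set $\zeta_2$ with $\omega_{h_2}\cup\zeta_2^{+(r+k)}\preceq\omega_{h_3}$, and $b$ with $(1-p_2)^b\leq\varepsilon$. Put
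\[
\omega'=\big(\omega_{h_1}\cup\zeta_1^{+k}\cup\zeta_2^{+(r+k)}\big)\setminus S.
\]
It suffices to show that for every finite $\Lambda\supset S^{+3k}$, with probability at least $(1-4\varepsilon)^t$, there are $t$ vertices of $S^{+2k}$ joined to $V\setminus\Lambda$ in $\omega'$.

We grow a set $\cK$ in rounds, starting from $V\setminus\Lambda$. We stop when a round fails or when $|\cK\cap S^{+2k}|\geq t$. Two properties hold at the start of each round. First, every vertex of $\cK\cap\Lambda$ is joined to $V\setminus\Lambda$ in $\omega'$. Second, we have revealed $\omega_{h_1}$ only in $\overline\cK$, $\zeta_1$ only in $\cK$, and $\zeta_2$ only at $b$ vertices per earlier round. Given $\cK$, define the finite sets
\begin{gather*}
U=\{x:\dist(x,\cK)\geq k,\ \dist(x,S)\geq k+1\},\\
U_1=\{x\in U:\dist(x,\cK)=k\},\qquad U_2=\{x\in U:\dist(x,S)=k+1\}.
\end{gather*}
A path can leave $U$ only from $U_1\cup U_2$. Since $\dist(U,\overline\cK)>2\ell$, the restrictions of $\omega_{h_1}$ and $\zeta_1$ to $U$ have their unconditional law given the past.

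For $x\in U$, let $Q_x$ be the component of $x$ in $B_r(x)\cap U$, and let $\cC_x$ be its cluster in $Q_x\cup(\omega_{h_1}\cap U)$. Consider the increasing events
\[
E_1(x)=\{Q_x\cap U_1\neq\emptyset\text{ or }|\cC_x\cap U_1|\geq n\},\qquad E_2(x)=\{\cC_x\cap U_2\neq\emptyset\}.
\]
Either $Q_x$ meets $U_1\cup U_2$, or $Q_x=B_r(x)$. By the choice of $r$, the union of the two events has probability at least $1-\varepsilon^2$ in both cases. By Harris' inequality, $\Pr[E_i(x)]\geq1-\varepsilon$ for some $i$, and we then say that $x$ has \emph{type} $i$. Vertices of $U_i$ have type $i$. A \emph{midpoint} is a vertex of type $1$ that is equal or adjacent to a vertex of type $2$. Every path in $U$ from $U_2$ to $U_1$ contains a midpoint.

Consider an infinite self-avoiding path from $S$, and its last vertex at distance $k+1$ from $S$. Either this vertex is within distance $k-1$ of $\cK\cap S^{+2k}$, or it lies in $U_2$ and the path continues inside $U$ until it reaches $U_1$. By Lemma~\ref{lem:iso}, there are therefore at least $c|S|^{1/2}-t|B_k|$ midpoints. This is at least $bt$ if $c_\varepsilon$ is small.

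In the round, we reveal $\zeta_2$ at $b$ midpoints where it is still unknown. The round fails if none of them lies in $\zeta_2$. Otherwise, pick one, $x$, that does, and a vertex $y$ of type $2$ with $|x-y|\leq1$. Reveal $\cC_x$ and $\cC_y$, and reveal $\zeta_1$ on $\cC_x\cap U_1$. The round succeeds if $E_2(y)$ occurs and $U_1$ meets $Q_x\cup(\cC_x\cap\zeta_1)$. Given the past, success has probability at least $1-4\varepsilon$.

On success, $\omega'$ contains the connected set $\cC_x\cup\cC_y$. It also contains the ball of radius $k$ around some vertex of $\cC_x\cap U_1$, and this ball meets $\cK$. We may therefore add $\cC_x\cup\cC_y$ to $\cK$ and keep both properties. This adds a vertex of $U_2\subset S^{+2k}$, so at most $t$ rounds are needed. Claim \eqref{eq:touch} follows.

\smallskip
\emph{Step 2: conclusion.} Take a $p$-set $\zeta$ with $\omega_{h_3}\cup\zeta^{+3k}\preceq\omega_h$. Put $\varepsilon=p/8$ and $t=\lfloor c_\varepsilon|B_{m-1}|^{1/2}\rfloor$. Let $\mathcal M$ be the cluster of $o$ in $B_{m-1}\cup\omega_{h_3}\cup\zeta^{+3k}$, and let $\mathcal I$ be the union of the infinite clusters of $\omega_{h_3}$. Consider the event
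\[
\mathcal D=\{|\mathcal M|<\infty,\ |\mathcal M^{+3k}\cap\mathcal I|\geq t\}.
\]
For finite $M$, the event $\{\mathcal M=M\}$ is independent of $\omega_{h_3}\setminus M^{+k}$. Applying \eqref{eq:touch} to $S=M^{+k}$ gives $\Pr[\mathcal D]\geq(1-p/2)^t\,\Pr[|\mathcal M|<\infty]$.

For an upper bound, define $\mathcal M'$ like $\mathcal M$, with $\zeta\setminus\mathcal I$ in place of $\zeta$. If $\mathcal M$ is finite, then $\zeta$ avoids $\mathcal M^{+3k}\cap\mathcal I$, and so $\mathcal M=\mathcal M'$. Conditioning on $\omega_{h_3}$ and $\zeta\setminus\mathcal I$, which determine $\mathcal M'$, gives $\Pr[\mathcal D]\leq(1-p)^t$. Hence $\Pr[|\mathcal M|<\infty]\leq e^{-pt/2}\leq e^{-cm}$. If $\mathcal M$ is infinite, then $B_m\lr\infty$ in $\omega_{h_3}\cup\zeta^{+3k}$, and the proposition follows.
\end{proof}

\subsection{Disconnection for the free field}

\begin{proposition}\label{prop:holes}
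For every $h<h_*$, there are arbitrarily large $L$ such that
\[
\Pr\big[B_L\nlr\partial B_{R_+(L)}\text{ in }\{\varphi\geq h\}\big]\leq1/R_+(L).
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails for all large $L$. Put $\eta=(h_*-h)/6$ and $\mathcal J=[h+\eta,h+4\eta]$. Let $L$ be large and $m=R_+(5L)$. By our assumption and \eqref{eq:tail}, every $L$-model $\omega$ with levels in $\mathcal J$ satisfies, for all $x$,
\begin{equation}\label{eq:block}
\Pr[B_{5L}(x)\nlr\partial B_m(x)]\geq1/(2m).
\end{equation}

\emph{Pivotal balls.} Let $A=\{B_r\lr\partial B_n\}$, where $n-r>2m$. Let $\mathrm{Piv}_x$ be the event that $A$ holds for $\omega\cup B_{5L}(x)$ but not for $\omega\setminus B_{5L}(x)$. For $a,b\in B_{5L+1}(x)$, consider the events
\begin{align*}
E^+&=\{a\in B_r\text{ or }a\lr B_r\}\cap\{b\in\partial B_n\text{ or }b\lr\partial B_n\},&H^+&=\{a\lr b\text{ in }B_{R(L)}(a)\},\\
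E^-&=\{A\text{ fails for }\omega\setminus B_{5L}(x)\},&H^-&=\{B_{5L}(x)\nlr\partial B_m(x)\}.
\end{align*}
Clearly $E^+\cap H^+\subset A$. On $E^-\cap H^-$, an open path from $B_r$ to $\partial B_n$ would have to meet $B_{5L}(x)$, and hence stay in $B_m(x)$. This is impossible, since $n-r>2m$. Moreover, $\mathrm{Piv}_x$ is contained in the union over $a,b$ of the events $E^+\cap E^-$. Apply Lemma~\ref{lem:glue} with $W=B_{2m}(x)$, use Lemma~\ref{lem:two} and \eqref{eq:block}, and sum over $a$, $b$ and $x$. This gives
\begin{equation}\label{eq:piv}
\sum_x\Pr[\mathrm{Piv}_x]\leq\exp\{CL^{0.7}\}\,I(A).
\end{equation}

\emph{Changing the range.} Put $\eta_L=L^{-0.1}$ and $\pi^\ell(u)=\Pr[A\text{ holds for }\{\varphi^\ell\geq u\}]$. Let $(\ell,\ell')$ be $(L,2L)$ or $(2L,L)$. We claim that if $[u-2\eta_L,u]\subset\mathcal J$, then
\begin{equation}\label{eq:compare}
\pi^\ell(u)\leq\pi^{\ell'}(u-2\eta_L).
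\end{equation}
Let $\Xi$ be a $t$-set and $0\leq s\leq s_0:=\eta_L/(2a_{2L})$. Declare $x\notin\Xi$ open if $\varphi^\ell_x\geq u-sa_\ell$, and $x\in\Xi$ open if $\varphi^{\ell'}_x\geq u-\eta_L-sa_{\ell'}$. Let $f(t,s)$ be the resulting probability of $A$, a smooth function. Given $\Xi$, we have an $L$-model with levels in $\mathcal J$, and $\partial_sf$ is the average of $I(A)$ over $\Xi$.

Adding $x$ to $\Xi$ destroys $A$ only if $\mathrm{Piv}_x$ occurs and $|\varphi^{2L}_x-\varphi^L_x|>\eta_L/2$. The first event does not depend on whether $x\in\Xi$, nor on $Z$ in $B_{3L}(x)$. The second depends only on $Z$ in $B_{2L}(x)$. By Russo's formula, \eqref{eq:tail} and \eqref{eq:piv}, for large $L$,
\[
\partial_tf\geq-2\exp\{-cL^{0.8}+CL^{0.7}\}\,\partial_sf\geq-s_0\,\partial_sf.
\]
So $f(t,ts_0)$ is non-decreasing in $t$, which gives \eqref{eq:compare}.

\smallskip
\emph{Conclusion.} Fix a large $L_0$ with $\sum_{j\geq0}2\eta_{2^jL_0}\leq\eta$. Let $n$ be large and $r\leq n/2$. Let $L_n$ be the least scale of the form $2^jL_0$ with $2R_+(5L_n)\geq n/2$. Then \eqref{eq:compare} applies at all smaller scales of this form. Also $L_n\geq c(\log n)^{10/7}$, so by \eqref{eq:tail} we have $|\xi^{L_n}|\leq\eta$ on $B_n$, except with probability $n^{-2}$. Iterating \eqref{eq:compare} in each direction, we obtain
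\[
\pi^\infty(h+5\eta)\leq\pi^{L_0}(h+3\eta)+n^{-2},\qquad\pi^{L_0}(h+2\eta)\leq\pi^\infty(h)+n^{-2}.
\]
With $r=0$ and $n\to\infty$, the first inequality shows that $\{\varphi^{L_0}\geq h+3\eta\}$ percolates. Now take $n=R_+(r)$. The second inequality and Proposition~\ref{prop:finite} give $1-\pi^\infty(h)\leq e^{-cr}+n^{-2}\leq1/n$ for all large $r$. This contradicts our assumption.
\end{proof}

\subsection{Merging large clusters}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Put $\eta=(h_*-h)/4$, $k=4d+1$ and $K=8^{k+1}$. Let $L\to\infty$ along the scales given by Proposition~\ref{prop:holes} at level $h+3\eta$. Note that $L$ and $R(L)$ are $\rho^{o(1)}$, while $R_+(L)$ grows faster than any power of $\rho$.

We work with the models $\{\varphi^L\geq u\}$, $u\in[h,h+2\eta]$, in $\Lambda=B_{K\rho}$ or $\Lambda=B_{2K\rho}$. Call a pair $(a,b)$ \emph{close} if $a\in B_{3K\rho/4}$ and $|a-b|\leq3L$. For $F$ as in \eqref{eq:merge}, that inequality and Lemma~\ref{lem:two} give
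\begin{equation}\label{eq:sum}
\sum_{(a,b)\text{ close}}\Ex[F^{ab}-F]\leq-\rho^{1/10}\frac{d}{du}\Ex[F].
\end{equation}

\emph{Proof of (U1).} Let $\Lambda=B_{K\rho}$ and $r_i=4\cdot8^i\rho$ for $0\leq i\leq k$, so that $r_k=K\rho/2$. Let $F_i$ be the least number of classes meeting $\partial B_{K\rho}$ whose $L$-neighbourhoods cover $B_{r_i}$. If there is no such cover, put $F_i=|\Lambda|+1$. Then \eqref{eq:sum} applies to $-F_i$. Let $\mathcal D$ be the event that $B_{r_k}$ has such a cover. By Proposition~\ref{prop:holes} and \eqref{eq:tail},
\[
\Pr[\mathcal D^c]\leq|\Lambda|\big(1/R_+(L)+2e^{-cL}\big)\leq\rho^{-2d}.
\]

Let $i<k$, and suppose that $\mathcal D$ occurs and $F_i\geq2$. Fix an optimal family for $F_{i+1}$. At least $F_i$ of its members come within distance $L$ of $B_{r_i}$, and each of these has at least $r_i/2$ vertices in $B_{2r_i}$. Let $\cC$ be one of them. Put $U=\cC^{+L}$, and let $U'$ be the $L$-neighbourhood of the other members. Then $U\cup U'\supset B_{8r_i}$, and each of $U$ and $U'$ has at least $r_i/2$ vertices in $B_{2r_i}$.

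Either $|U\cap U'\cap B_{2r_i}|\geq r_i/4$, or $|B_{2r_i}\setminus U|\geq r_i/4$. In the second case, Lemma~\ref{lem:iso} gives $e(U,B_{8r_i})\geq c\sqrt\rho$. In both cases, $|\overline U\cap U'\cap B_{8r_i}|\geq c\sqrt\rho$. There are therefore at least $c\sqrt\rho\,L^{-d}$ close pairs $(a,b)$ with $a\in\cC$ and $b$ in another member. Merging any such pair lowers $F_{i+1}$. Summing over $\cC$ and using \eqref{eq:sum}, we get
\[
c\sqrt\rho\,L^{-d}\,\Ex[(F_i-1)\one_{\mathcal D}]\leq\rho^{1/10}\frac{d}{du}\Ex[F_{i+1}].
\]
The functions $f_i(u)=\Ex[F_i-1]$ are nonnegative and non-decreasing, and we have shown that $f_i\leq\rho^{-1/3}f_{i+1}'+C\rho^{-d}$. Averaging over an interval of length $\eta/k$ gives
\[
f_i(u)\leq\rho^{-1/4}f_{i+1}(u+\eta/k)+C\rho^{-d}.
\]
After $k$ iterations, $f_0(h+\eta)\leq\rho^{-k/4}|\Lambda|+C\rho^{-d}\to0$. Hence (U1) holds with probability tending to $1$, uniformly in $u\leq h+\eta$.

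\smallskip
\emph{Proof of (U2).} Let $\Lambda=B_{2K\rho}$, and let $F$ be the sum of the squared sizes of the classes. Since $0\leq F\leq C\rho^{2d}$, there is $u\in[h,h+\eta]$ at which $-\frac{d}{du}\Ex[F]\leq C\rho^{2d}$. If (U2) fails, there are two clusters of size at least $c(\rho/L)^d$, with at least $c(\rho/L)^d$ close pairs between them. Merging such a pair raises $F$ by at least $c(\rho/L)^{2d}$. By \eqref{eq:sum}, (U2) fails at this level $u$ with probability at most $CL^{3d}\rho^{1/10-d}$, which tends to $0$.
\end{proof}

\end{document}
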